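\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\title{Restricted Isometry of the Discrete Fourier Transform\\ from $O(k\log N)$ Random Rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\epsilon}
\newcommand{\lsim}{\lesssim}
\newcommand{\gsim}{\gtrsim}
\newcommand{\wh}{\widehat}

\begin{document}
\maketitle

\begin{abstract}
We prove that $O(k\log N)$ random rows of the $N\times N$ discrete Fourier matrix, suitably scaled, satisfy the restricted isometry property of order $k$ with high probability. This holds for every $N$ and every $k$, is optimal up to a constant factor, and confirms a conjecture of Rudelson and Vershynin. The best previous bound was $O(k\log k\log(N/k))$ (Burstein, Iosevich and Krause, 2026). That bound is tight for the Hadamard--Walsh matrix, so an improvement has to use the arithmetic of the cyclic group.

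The proof gives short descriptions of the sets on which a sparse trigonometric polynomial is large. We split the frequencies into sets of small doubling, which we treat by repeated dilation, and sets of small additive energy, which we treat by hashing and subsampling.
\end{abstract}

\section{Introduction}

This work is motivated by a basic question of compressed sensing: how many random Fourier measurements preserve the norm of every sparse vector? A matrix $M\in\mathbb C^{m\times N}$ has the \emph{restricted isometry property} (RIP) of order $k$ with constant $\delta$ if
\[
(1-\delta)\|x\|_2^2\le\|Mx\|_2^2\le(1+\delta)\|x\|_2^2
\]
for every $x$ with at most $k$ nonzero entries. The property implies stable recovery of all sparse vectors by $\ell_1$ minimization \cite{CT06}, and it yields fast Johnson--Lindenstrauss embeddings \cite{KW11}. The \emph{random partial Fourier matrix} has entries $m^{-1/2}\exp(2\pi\mathbf i\,at_i/N)$, where $a\in\Z_N$ indexes the columns and $t_1,\dots,t_m\in\Z_N$ are independent and uniform.

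Rudelson and Vershynin \cite{RV08} conjectured that $m=O(k\log N)$ rows suffice. Cheraghchi, Guruswami and Velingker \cite{CGV13} highlighted the problem while relating RIP to list decoding, and the correct order of $m$ is Open Problem 6.1 in \cite{Ban15}. We prove the conjecture. The following is a simplified form of Theorem~\ref{thm:main}.

\begin{thm}[Main, simplified]\label{thm:intro}
For every $\delta>0$ there is $C_\delta$ such that, for all $N\ge2$, $k\le N$ and $m\ge C_\delta k\log N$, the random partial Fourier matrix has RIP of order $k$ with constant $\delta$ with probability at least $1-1/N$.
\end{thm}

The order $k\log N$ is optimal for $k\ge2$ and small constant $\delta$. Every RIP matrix needs $\Omega(k\log(N/k))$ rows \cite{FPRU10}. Also, for any constant $C$, a sample of size $o(k\log k)$ is likely to miss an arc of relative length $C/k$, and a Dirichlet kernel centered in that arc then violates RIP. See also \cite{BLM18}. We do not claim that our dependence on $\delta$, namely $\delta^{-2}\log^4(1/\delta)$, is sharp.

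\subsection{Related results}

For constant $\delta$, Cand\`es and Tao \cite{CT06} proved that $O(k\log^6N)$ rows suffice. This was improved to $O(k\log^2k\,\log(k\log N)\log N)$ in \cite{RV08}, to $O(k\log^3k\log N)$ in \cite{CGV13}, to $O(k\log k\log^2N)$ by Bourgain \cite{Bou14}, and to $O(k\log^2k\log N)$ by Haviv and Regev \cite{HR17}. Recently Burstein, Iosevich and Krause \cite{BIK26} obtained $O(k\log(2k)\log(2N/k))$.

All these proofs apply equally to the Hadamard--Walsh matrix. For that matrix, B{\l}asiok, Lopatto, Luh, Marcinek and Rao \cite{BLLMR} showed that $\Omega(k\log k\log(N/k))$ rows are necessary in a wide range of $k$, because $\mathbb F_2^n$ has many subgroups. Thus Theorem~\ref{thm:intro} is false for general bounded orthonormal systems, and it gives nothing new for the codes over a fixed field studied in \cite{CGV13}. A similar gap between $\Z_N$ and $\mathbb F_2^n$ appears in Green's work on cliques in random Cayley graphs \cite{Gre05}. Our strategy of covering structured sets by a small family is close in spirit to the work of Alon and Pham on those graphs \cite{AP25}.

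\subsection{Proof technique}

Normalize a $k$-sparse $x$ so that $\|x\|_2^2=1/k$, and consider the set on which its Fourier transform has modulus at least $u$. A union bound over $k\log N$ rows can afford about $u^{-2}\log N$ bits to describe this set, and this budget is shared among all $u$. Maurey's empirical method uses $u^{-2}\log k$ frequencies at $\log N$ bits each. There are two sources of savings. If the set, or the support of $x$, is known to lie in a set only $e^D$ times larger, then one of the logarithms can be replaced by $D$. And a set that carries only an $e^{-D}$ fraction of the energy can afford a description $D$ times longer, by the Poisson tail bound. The proof makes the two occurrences of $D$ match. It has three steps.

\medskip\noindent\textbf{Step 1:} Suppose the support of $x$ is approximately known. We cover the large values of the transform in two complementary cases. For a support of small doubling, a Riesz product in $t,2t,4t,\dots$ extracts many bits of information from one point $t$. This is the step that fails in $\mathbb F_2^n$. For a support of small additive energy, a small random sample of the large values determines a cover of the others.

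\medskip\noindent\textbf{Step 2:} We show that whenever large values carry noticeable energy, the frequencies responsible for them can be located at the right cost. This is the most technical step.

\medskip\noindent\textbf{Step 3:} We locate frequencies only when they are needed, and charge each location step to the frequencies that it finds. A union bound and a chaining argument finish the proof.

\medskip
Several ingredients come from earlier work. The use of one relative entropy potential across all amplitudes is the main idea of \cite{BIK26}, and our final chaining follows \cite{Bou14,HR17}. Riesz products are the classical tool behind Chang's lemma \cite{Cha02}. Dilation by $2$ is used to exploit the absence of torsion in \cite{GMT25}. Our hashing is borrowed from sparse Fourier transform algorithms \cite{HIKP12}, and our encodings use rejection sampling \cite{HJMR10} and sample compression \cite{LW86}.

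\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:records} sets up descriptions and their costs. Section~\ref{sec:cover} carries out Step 1. Section~\ref{sec:main} states the result of Step 2 (Theorem~\ref{thm:locate}) and derives the main theorem from it. Section~\ref{sec:locate} proves Theorem~\ref{thm:locate}. Standard tools are in the appendix.

\medskip\noindent\textbf{Notation.}
Except in Theorem~\ref{thm:main} and Proposition~\ref{prop:prime}, $N$ is a sufficiently large prime. Put $G=\Z_N$, $n=\ln N$, $e(s)=\exp(2\pi\mathbf i s/N)$ and $\hat x(t)=\sum_ax(a)e(at)$. Norms use counting measure, so $\|\hat x\|_2^2=N\|x\|_2^2$. We write $\mu$ for the uniform probability measure on $G$ and $\nu$ for the empirical measure of $t_1,\dots,t_m$. The letters $C,c$ denote positive absolute constants that may vary, and $f\lsim g$ means $f\le Cg$.

The restriction of $x$ to $A$ is $x_A$. A vector is \emph{$k$-flat} if it has at most $k$ nonzero entries, each of modulus at most $1/k$; here $k\ge1$ may be real. Put $\Spec_u(x)=\{t:|\hat x(t)|\ge u\}$. A \emph{level} is a number $u\in\{1,\frac12,\frac14,\dots\}$. All thresholds that we use are at least $N^{-C}$, so there are $O(n)$ levels. For sets $B_u$ indexed by levels, let $\mass(B_u)=\sum_uu^2\mu(B_u)$. Summing geometric series gives
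\begin{equation}\label{eq:mass}
\mass(\Spec_u(x))\le2\|x\|_2^2,\qquad
\sum_{u\ge w}u^2\mu(\Spec_{2u}(x))\le2\int(|\hat x|-w)_+^2\,d\mu .
\end{equation}
The \emph{correlation} of two vectors is
\[
\beta(x,y)=\max\Big\{\Big|\sum_t\wh{x'}(t)y'(t)\Big|\;:\;|x'|\le|x|,\ |y'|\le|y|\text{ entrywise}\Big\}.
\]
It is symmetric, and subadditive in each argument. The additive energy $\En(S)=N^{-1}\|\wh{1_S}\|_4^4$ counts the solutions of $a+b=a'+b'$ in $S$. It is monotone, $\En^{1/4}$ is subadditive, and H\"older's inequality gives
\begin{equation}\label{eq:holder}
\beta(x,y)\le(\|y\|_1\|y\|_2)^{1/2}\,\|x\|_\infty\,\big(N\En(\supp\,x)\big)^{1/4}.
\end{equation}

\section{Descriptions and their costs}\label{sec:records}

An encoder, who sees all the data, writes a \emph{record} for a decoder, who knows only $N,k,\delta,m$ and a public random tape. Neither is computationally bounded. An object is \emph{known} if the decoder can compute it from the record read so far. A record consists of bits and pointers, and the decoder always knows which kind comes next. A bit costs $1$. Given known sets $Q\subseteq G$ and $I\subseteq[m]$, a \emph{pointer} is a pair $(i,t_i)$ with $i\in I$ and $t_i\in Q$. It costs $1+\log_2(1+|I|\mu(Q))$. The sample point $i$ is then \emph{used} and may not be pointed to again. Sample points with different indices count as different points.

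Cost bounds refer to expectations over the tape. If a randomized step succeeds with probability $\Omega(1)$, the encoder can repeat it on fresh parts of the tape and send the number and the record of the first successful attempt. This changes the cost by a constant factor, and we do it without comment. Real parameters are rounded to powers of two, and naming one costs $O(n)$.

We use two ways of adding costs. If a record has a block of cost $c_u$ for each level $u$, read in order of decreasing $u$, its \emph{graded cost} is $\sum_uu^2c_u$. An object indexed by $u$ must then be known after block $u$. If a record has a block of cost $c_X$ at each \emph{time} $X=1,4,16,\dots$, its \emph{timed cost} is $\sum_Xc_X/X$. In both sums we may replace block costs by cumulative costs, losing a constant factor.

\begin{lem}\label{lem:union}
Fix the tape. With probability at least $1-N^{-9}$ over the sample, the following hold for every record, of cost $s$ say, and the function $\phi$ on $G$ that it determines.
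\begin{enumerate}
\item[(a)] If $\phi\ge0$, then $\sum_{i\ \mathrm{unused}}\phi(t_i)\le m\int(e^\phi-1)\,d\mu+O(s+n)$.
\item[(b)] If the record has no pointers and $|\phi|\le1$, then
\[
\Big|\int\phi\,d(\nu-\mu)\Big|\lsim\sqrt{\mu(\supp\,\phi)(s+n)/m}+(s+n)/m .
\]
\end{enumerate}
\end{lem}

\begin{proof}
A given string with $j$ pointers agrees with the sample with probability $N^{-j}$. Conditioned on this, $\exp(\sum_{\rm unused}\phi(t_i)-m\int(e^\phi-1)d\mu)$ has mean at most $1$. At each position, the sum of $4^{-\mathrm{cost}}$ over the possible next symbols, with pointers weighted by $1/N$, is at most $1/2$. So the sum of these exponentials over all records, with weights $4^{-s}$, has mean at most $2$. Markov's inequality gives (a). Part (b) follows from Bernstein's inequality and a union bound with the same weights.
\end{proof}

A \emph{target} is either a subset of $G$, measured by $\mu$, or a set of unused sample points, measured by $\nu$.

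\begin{lem}\label{lem:name}
If a nonempty target $V$ lies in a known set $Q$ and has measure at least $e^{-\ell}\mu(Q)$, where $\ell\ge1$, then some member of $V$ can be named at cost $O(\ell)$.
\end{lem}

\begin{proof}
For $\mu$, send the position of the first member of $V$ in a public sequence of uniform points of $Q$. For $\nu$, let $v=\max(1,e^{-\ell}m\mu(Q))$, and let the tape put each index into $I$ with probability $1/v$. With constant probability $I$ meets $V$ and $|I|\le4m/v$. Then send a pointer.
\end{proof}

Write $z=\sum_\sigma\sigma z_\sigma$, where $\sigma\in\{\pm1,\pm\mathbf i\}$ and the $z_\sigma\ge0$ are the positive and negative parts of $\mathrm{Re}\,z$ and $\mathrm{Im}\,z$. A \emph{$w$-sample} of $z$ is the vector $Z(t)=w\sum_\sigma\sigma N_\sigma(t)$, where the $N_\sigma(t)$ are independent Poisson variables with means $z_\sigma(t)/w$. Thus $\E Z=z$. If $\|z\|_1\lsim1$ and $u\le1$, Bernstein's inequality gives
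\begin{equation}\label{eq:maurey}
\Pr\big[|\hat Z(a)-\hat z(a)|\ge u\big]\le4\exp(-cu^2/w).
\end{equation}
The next two lemmas are proved in the appendix.

\begin{lem}[Sampling]\label{lem:sample}
Suppose $z$ is supported on a known set $Q$, $\|z\|_1\le L$ and $|Q|\|z\|_2^2\le e^\ell L^2$, where $\ell\ge1$. Then the points and phases of a $w$-sample of $z$ can be sent at cost $O(1+\ell L/w)$.
\end{lem}

\begin{lem}[Descent]\label{lem:descent}
Let $\|z\|_1\le1$, $\|z\|_2^2\le1/k$ and $\lambda\ge1$. Give each point of $\supp\,z$ one of at most $e^\lambda$ labels, hidden from the decoder. Let $P$ be a known set that may grow, with $|P|\le e^\lambda k$ throughout. For every restriction $z'$ of $z$ to a known set of labels with $\supp\,z'\subseteq P$, the decoder maintains an estimate of $\wh{z'}$. A \emph{correction at level $u$} consists of a point at which such an estimate errs by at least $u$, and two more bits. The sum of $u^2$ over all corrections is $O(\lambda)$.
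\end{lem}

By Lemma~\ref{lem:name}, we can keep correcting until the points of a target in $Q$ with error at least $u$ have measure at most $e^{-\ell}\mu(Q)$, paying $O(\ell)$ per correction. Paying $O(n)$ per correction, we can make the error less than $u$ everywhere.

\section{Covering the large spectrum}\label{sec:cover}

Let $|S|\le k$. For $H=1,2,4,\dots$ in turn, remove from $S$, for as long as possible, sets $A$ with
\[
|A|\ge e^{-H}k,\qquad|A-2\cdot A|\le e^H|A|,\qquad\text{where }2\cdot A=\{2a:a\in A\}.
\]
We call these sets the \emph{pieces} of $S$, and write $H(A)$, or $H(a)$ for $a\in A$, for the value of $H$ at which $A$ is removed. The pieces partition $S$, and at most $2e^H$ of them have $H(A)\le H$. By Proposition~\ref{prop:add}(a),
\begin{equation}\label{eq:pieces}
\En(\{a\in S:H(a)>H\})\le e^{-cH}k^3\qquad(H\ge C).
\end{equation}

\subsection{Supports of small doubling}

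Consider vectors $x_i$ supported on sets $A_i$, where
\begin{equation}\label{eq:mixture}
|x_i|\le w_i/|A_i|,\qquad\sum_iw_i\le4,\qquad|A_i-2\cdot A_i|\le e^{H_i}|A_i|,\qquad1\le H_i\le\lambda.
\end{equation}
Put $\bar H=\sum_iw_iH_i$. An index $i$ may become \emph{active} at some level, and it then stays active. From that level on, the decoder has a set $P_i$, from a list of at most $e^\ell$ known sets, with
\begin{equation}\label{eq:touch}
|P_i|\le e^\ell k,\qquad|A_i\cap P_i|\ge e^{-\lambda}k.
\end{equation}
For each level $u$, let $V_u$ be a target whose points satisfy $\sum_{i\text{ active at }u}|\hat x_i(t)|\ge u$.

\begin{lem}[Dilation]\label{lem:dil}
Assume \eqref{eq:mixture} and \eqref{eq:touch}, with $\lambda\le\min(\ell,n/4)$, and let $e^{-\lambda}\le\eps\le1/2$. Suppose $V_u$ lies in a known set $Q_u$ with $\mu(Q_u)\le e^\ell/(ku^2)$. At graded cost $O((1+\bar H\ell^2/\lambda)\log(1/\eps))$ we can describe sets $Q'_u\subseteq Q_u$ with $\mu(Q'_u)\le e^{C\lambda}/(ku^2)$, such that each member of $V_u$, with probability at least $1-\eps$, lies in $Q_u'$, is used, or lies in a discarded set of measure at most $e^{-\ell}/(ku^2)$.
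\end{lem}

\begin{proof}
\emph{One trial.} Choose $i$ with probability $w_i/4$, and do nothing with the remaining probability. Drop the subscript $i$ from $A,P,H$, and let $B=\lceil\lambda/H\rceil$. Choose independent uniform points $a_0\in A\cap P$ and $a_1,\dots,a_B\in A$. Given these, choose fourth roots of unity $\sigma_1,\dots,\sigma_B$ with means $|A|x_i(a_b)/(2w_i)$. Put $s_b=a_b-2^ba_0$. The outcome of the trial is $(i,s)$. Let $p$ be the conditional law of $(a_0,\sigma)$ given this outcome.

Under $p$, the point $a_0$ is uniform on $A_s=\{a\in A\cap P:2^ba+s_b\in A\text{ for all }b\}$. Each $s$ has probability $|A_s|/(|A\cap P||A|^B)$. Since $s_b-2s_{b-1}\in A-2\cdot A$, there are at most $(e^H|A|)^B$ possible values of $s$. Therefore
\begin{equation}\label{eq:fibre}
\E_s\,|A_s|^{-1}\le e^{HB}/|A\cap P|\le e^{3\lambda}/k.
\end{equation}
Define $F(t)=B^{-1}\sum_{b=1}^B|\E_p\,\sigma_be(2^ba_0t)|$. As $2^ba_0$ and $a_b$ differ by a constant under $p$, we have $\E_sF(t)\ge|\hat x_i(t)|/(2w_i)$. So $\E[F(t)1_{i\text{ active}}]\ge u/8$ for $t\in V_u$. It follows that for some $r\in\{1,2,4,\dots\}$,
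\begin{equation}\label{eq:ratio}
\Pr[i\text{ is active at }u\text{ and }F(t)\ge ru/16]\gsim r^{-3/2}.
\end{equation}

\emph{Covering the points where $F$ is large.} The decoder keeps a distribution $\pi$ on $P\times\{\pm1,\pm\mathbf i\}^B$, initially uniform. It stays in the convex set $\mathcal K$ of distributions whose marginal on $P$ is bounded by a known number in $[1/|A_s|,2/|A_s|]$. Note that $p\in\mathcal K$. For $0<\alpha\le1$, let $R(\pi,\alpha)$ be the set of $t$ such that
\[
\Big|\E_\pi\prod_{b=1}^B\big(\sigma_be(2^bat)\big)^{\xi_b}\Big|\ge\alpha2^{-B}/8\quad\text{for some nonzero }\xi\in\{0,\pm1\}^B.
\]
This set is empty for the uniform $\pi$. The integer $\sum_b\xi_b2^b$ is nonzero and has modulus less than $N$, so it is invertible in $G$. Parseval's identity therefore gives
\begin{equation}\label{eq:R}
\mu(R(\pi,\alpha))\lsim12^B/(\alpha^2|A_s|).
\end{equation}
Suppose $F(t)\ge\alpha$ but $t\notin R(\pi,\alpha)$. Choose fourth roots of unity $\zeta_b$ so that the functions $\phi_b=\mathrm{Re}(\zeta_b\sigma_be(2^bat))$ satisfy $\sum_b\E_p\phi_b\ge B\alpha/2$. Put $\psi=\prod_b(1+\alpha\phi_b/4)$. Using $\ln(1+v)\ge v-v^2$ for $|v|\le1/4$, and expanding the product, we get
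\[
\E_p\ln\psi\ge B\alpha^2/16,\qquad
\E_\pi\psi\le1+\big((1+\alpha/4)^B-1\big)\alpha2^{-B}/8\le1+B\alpha^2/32 .
\]
A \emph{step} consists of sending $t$ and $\zeta$. The decoder replaces $\pi$ by the information projection of $\psi\pi/\E_\pi\psi$ onto $\mathcal K$. By the Pythagorean inequality for such projections \cite{Csi75}, $\KL(p\|\pi)$ decreases by at least $B\alpha^2/32$. Initially it is at most $\ln(|P|/|A_s|)+B\ln4$, which has mean $O(\ell)$ by \eqref{eq:fibre}. So the sum of $\alpha^2$ over all steps of a trial has mean $O(\bar H\ell/\lambda)$.

\emph{The construction.} For each $r$, draw $Cr^{3/2}\log(1/\eps)$ independent trials, and keep them through all levels. At a level $u\le16/r$, take each such trial with active $i$ and put $\alpha=ru/16$. Make steps until the members of $V_u$ with $F\ge\alpha$ outside $R(\pi,\alpha)$ have measure at most $ce^{-\ell}/(r^2ku^2\log(1/\eps))$, and discard these members. The total discarded measure is at most $e^{-\ell}/(ku^2)$. Let $Q_u'$ be the union of the resulting sets $R(\pi,\alpha)\cap Q_u$.

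By \eqref{eq:fibre} and \eqref{eq:R}, $\E\mu(Q_u')\le e^{C\lambda}/(ku^2)$. We replace $Q'_u$ by the empty set if its measure exceeds $2/\eps$ times this bound. The covering claim now follows from \eqref{eq:ratio}. A step costs $O(\ell+\log r)$, including the name of its trial, by Lemma~\ref{lem:name}. The data $B,P,\mathcal K$ are sent with the first step of a trial, at mean cost $O(\ell)$. Since $u=16\alpha/r$, the graded cost is at most a constant times
\[
1+\sum_rr^{3/2}\log(1/\eps)\cdot r^{-2}(\bar H\ell/\lambda)(\ell+\log r).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:dil}
Assume \eqref{eq:mixture} and \eqref{eq:touch} with $\ell=\lambda\ge C\log n$. At graded cost $O(\bar Hn+\log^2n)$ we can describe sets $Q_u$ with $\mu(Q_u)\le e^{C\lambda}/(ku^2)$, such that each member of $V_u$, with probability at least $0.99$, lies in $Q_u$, is used, or lies in a discarded set of measure at most $e^{-\lambda}/(ku^2)$.
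\end{cor}

\begin{proof}
Start with $Q_u=G$. For $j=0,1,\dots$, apply Lemma~\ref{lem:dil} to the part of $V_u$ in the current $Q_u$, with $\ell_j=2^{-j}n$, $\lambda_j=c\ell_j$ and $\eps_j=2^{-j}/200$. For small $c$, the output of one application is a valid input for the next. Stop when $\lambda_j<\lambda$. The cost is $O(\sum_j(1+\bar H\ell_j)(j+1))$.
\end{proof}

\subsection{Supports of small energy}

For a power of two $w$, let $y_w$ and $y_{\ge w}$ be the restrictions of $y$ to $\{w\le|y|<2w\}$ and $\{|y|\ge w\}$.

\begin{lem}\label{lem:low}
Let $\lambda\ge C$, let $P$ be known with $|P|\le e^\lambda k$, and let $S\subseteq P$ satisfy $\En(S)\le e^{-100\lambda}k^3$. For any vector $y$, we can describe sets $Q_w$ with $|Q_w|\le e^{C\lambda}\|y\|_2^2/w^2$ such that the uncovered part $y'=\sum_w(y_w)_{G\setminus Q_w}$ satisfies
\[
\sum_{a\in S'}|\wh{y'}(a)|^2\le e^{-\lambda}\|\hat y\|_2^2\quad\text{for some }S'\subseteq S\text{ with }|S\setminus S'|\le e^{-\lambda}k.
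\]
If $y_{\ge w}$ satisfies the hypotheses of Lemma~\ref{lem:sample} with parameters $L,\ell$, then $Q_w$ costs $O(1+e^{-3\lambda}\ell Lk/(Nw))$.
\end{lem}

\begin{proof}
Put $\alpha=e^\lambda k/N$, $\eta=e^{-4\lambda}$ and $\theta=e^{-8\lambda}$. The decoder removes from $P$, for as long as possible, sets of size at least $e^{-\lambda}k$ and energy at most $e^{-100\lambda}k^3$. There are at most $e^{2\lambda}$ of them, so their union $\tilde P$ has energy at most $e^{-92\lambda}k^3$. By maximality, $S'=S\cap\tilde P$ misses fewer than $e^{-\lambda}k$ points of $S$.

Convolution with $\Gamma_0(t)=N^{-1}\sum_{a\in\tilde P}e(-at)$ is the orthogonal projection that restricts the transform to $\tilde P$. We have $\|\Gamma_0\|_2^2\le\alpha$ and $\|\Gamma_0\|_4^4\le e^{-92\lambda}\alpha^3$. Let $\Gamma$ be $\Gamma_0$ with its entries of modulus above $\theta^3\alpha$ deleted. Then $\|\Gamma-\Gamma_0\|_1\le\theta^{-9}e^{-92\lambda}\le\theta$. So convolution with $\Gamma$ is self-adjoint and has norm at most $2$.

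We claim the following. Let all nonzero entries of $z$ have modulus at least $w$, and put $\omega=w/(\theta\alpha)$. Then an $\omega$-sample $Z$ of $z$ determines a set of expected size $O(\theta^{-3}\|z\|_2^2/w^2)$ that contains each $t$ with $|\Gamma*z(t)|\ge\theta w$ with probability at least $3/4$. To see this, let $Y(t)=\omega^2\sum_s|\Gamma(t-s)|^2$, summed over the sampled points with multiplicity, and take the set
\[
\{|\Gamma*Z|\ge\theta w/2\}\cup\{Y\ge\theta^2w^2/32\}.
\]
The variance of $\Gamma*Z(t)$ is $\E Y(t)$, and the variance of $Y(t)$ is at most $\theta^4w^2\E Y(t)$. By Chebyshev's inequality, $t$ lies in the first set with probability at least $3/4$ if $\E Y(t)\le\theta^2w^2/16$, and in the second with probability at least $3/4$ otherwise. The size bound follows from $\|\Gamma*z\|_2\le2\|z\|_2$ and $\sum_t\E Y(t)\le2\omega\alpha\|z\|_1\le2\|z\|_2^2/\theta$.

We now build $Q_w$ and a restriction $y''_w$ of $y_w$, in order of decreasing $w$. Let $f$ be the currently uncovered part of $y_w$, and put $z=f+2\sum_{w'>w}y''_{w'}$. Call $t\in\supp f$ bad if $|\Gamma*z(t)|\ge\theta w$. While more than $\eta|\supp\,y_w|$ points are bad, use the claim to cover half of them, and update $f$ and $z$. This takes at most $2/\eta$ rounds. A bad point forces $\|z\|_1\ge\omega$, so each round costs $O(\ell L/\omega)$. This proves the bounds on size and cost. Let $y''_w$ be the final $f$ with its bad points deleted. The deleted part has norm at most $2\sqrt\eta\|y_w\|_2$.

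For $y''=\sum_wy''_w$ we obtain
\[
\langle\Gamma*y'',y''\rangle=\sum_w\mathrm{Re}\Big\langle\Gamma*\Big(y''_w+2\sum_{w'>w}y''_{w'}\Big),y''_w\Big\rangle\lsim(\theta+\sqrt\eta)\|y\|_2^2 .
\]
Since $\|y'-y''\|_2\le2\sqrt\eta\|y\|_2$, it follows that $\|\Gamma_0*y'\|_2^2\le e^{-\lambda}\|y\|_2^2$, as required.
\end{proof}

\begin{cor}\label{cor:low}
Let $x$ be $k$-flat and supported on a set $S$ as in Lemma~\ref{lem:low}. At graded cost $O(e^{-\lambda}n)$, plus $O(1)$ bits per level, we can describe sets $Q_u$ with $\mu(Q_u)\le e^{C\lambda}/(ku^2)$ and $\mass(\Spec_u(x)\setminus Q_u)\lsim e^{-\lambda/2}/k$.
\end{cor}

\begin{proof}
Apply the lemma to $y=\overline{\hat x}$, with $\ell=n$ and $L=\|y_{\ge w}\|_1$, and take at level $u$ the union of the sets with $w\ge u$. The cost bound follows from $\sum_ww\|y_{\ge w}\|_1\le2N/k$. For the mass, note that $\|y'\|_2^2=\sum_ax(a)\wh{y'}(a)\le2e^{-\lambda/2}N/k$, by Cauchy--Schwarz on $S'$ and on $S\setminus S'$.
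\end{proof}

\section{Proof of the restricted isometry result}\label{sec:main}

The following theorem is proved in Section~\ref{sec:locate}. Its record contains no pointers. One may always take $P=Q=G$ and $\ell=\max(n,D)$.

\begin{thm}[Locating the support]\label{thm:locate}
Let $1\le D\le\ell$. Let $x$ be $k$-flat and supported on a known set $P$ with $|P|\le e^\ell k$. Let $y$ be supported on a known set $Q$ with $\mu(Q)\le e^\ell/(ku^2)$, and suppose
\[
\|y\|_1\le1,\qquad\|\hat y\|_2^2\le e^Dku^2,\qquad\beta(x,y)\ge u.
\]
Then at cost $O(u^{-2}(D\ell+n))$ we can describe a set $P'$ with $|P'|\le e^{CD}k$ and $\beta(x_{P'},y)\ge u/100$.
\end{thm}

A \emph{scale} is a number $D\in\{1,4,16,\dots,D_{\max}\}$, where $D_{\max}$ is the first power of $4$ that is at least $n$. The statements of this section concern levels $u\ge1/N$.

\subsection{When to locate a frequency}

\begin{lem}\label{lem:schedule}
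Let $|S|\le k$. At timed cost $O(n)$, without pointers, we can describe sets $P_{D,u}$ for all scales $D<D_{\max}$ and levels $u$, with the following properties. The set $P_{D,u}$ is known at time $D/u^2$, grows as $u$ decreases, and has size at most $e^{CD}k$. Every $k$-flat $z$ supported on $S\setminus P_{D,u}$ satisfies
\begin{equation}\label{eq:tail}
\int(|\hat z|-u)_+^2\,d\mu\le e^{-D}/k.
\end{equation}
\end{lem}

\begin{proof}
Each $a\in S$ has a current scale $d(a)$, initially $D_{\max}$, which only decreases. For each $d<D_{\max}$ we keep a growing known set of size at most $e^{C_1d}k$ that contains the points of current scale $d$. Then $P_{D,u}$ is the union of these sets over $d\le D$ at the end of time $D/u^2$. At time $X=D/u^2$ we repeat the following \emph{move} while \eqref{eq:tail} fails for some $z$ supported on $\{a:d(a)>D\}$.

\emph{Classes.} Let $C_*$ be a large constant. If $d(a)>D$, let $j(a)$ be the largest $j\ge1$ such that $2^j\le\min(D,n/d(a))$ and one of the conditions
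\[
\text{(i)}\quad H(a)\ge C_*d(a),\qquad\qquad\text{(ii)}\quad H(a)\le2^{-j}D
\]
holds. Put $j(a)=0$ if there is no such $j$. Group the points into classes according to $j(a)$ and, when $j(a)\ge1$, the condition that holds.

If $z$ violates \eqref{eq:tail}, then $y=(|\hat z|-u)_+$ satisfies
\[
\beta(z,y)\ge u\|y\|_1+\|y\|_2^2\ge u\|y\|_1+e^{-D/2}\|\hat y\|_2/\sqrt k.
\]
By subadditivity there is a class, with parameter $j$ say, for which
\[
\rho:=\max_{S',\,y}\ \frac{\beta(1_{S'}/k,\,y)}{(|S'|/k)^{1/4}\big(u\|y\|_1+e^{-D/2}\|\hat y\|_2/\sqrt k\big)}\gsim2^{-j/100},
\]
where $S'$ ranges over nonempty subsets of the class. Take a maximizer with $\|y\|_1=1$. Put $\kappa=|S'|/k$ and $b=\beta(1_{S'}/k,y)$. The $\kappa k$-flat vector $1_{S'}/(\kappa k)$ has correlation $u_0=b/\kappa$ with $y$, and since $2^j\le D$,
\begin{equation}\label{eq:u0}
u_0^{-2}\lsim2^{j/50}\kappa^{3/2}u^{-2},\qquad\|\hat y\|_2^2\le e^{O(D)}\kappa ku_0^2.
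\end{equation}
We claim that at cost $O(2^{-j/10}\kappa Xn)$ we can describe $P'$ with $|P'|\le e^{CD}\kappa k$ and $\beta(1_{S'\cap P'}/k,y)\gsim b$.

\emph{Proof of the claim.} If $j=0$ or $\kappa\le2^{-j/4}$, apply Theorem~\ref{thm:locate} with $P=Q=G$ and use \eqref{eq:u0}. Otherwise put $\ell=2^{-j}n$. Then $\ell\ge D\ge2^j$, so $\ell\ge\sqrt n$, and $S'$ lies in a known set $P$ of size $e^{O(\ell)}k$. Choose a $k$-flat $z$ on $S'$ with $\sum_t|y||\hat z|=b$. Since $\|y\|_2\sqrt{N/k}\le e^{O(D)}b$, a function whose squared $L^2(\mu)$ norm is at most $e^{-CD}/k$ contributes at most $b/100$ to this sum. We now find a small set $Q$ with $\beta(z,y_Q)\ge b/2$.

In case (i), split $z$ according to $d=d(a)$. By \eqref{eq:pieces}, Corollary~\ref{cor:low} applies to each part with $\lambda=C_2d$, where $C_2$ is as large as we wish once $C_*$ is large. Let $Q$ be the union of the resulting sets at the levels nearest to $b/(100d)$. Outside $Q$, the transform of each part is at most $b/(50d)$, up to an error of squared $L^2(\mu)$ norm $O(e^{-\lambda/2}/k)$. Summing over $d$ gives $\beta(z,y_Q)\ge b/2$. The cost is $O(n/b^2)$.

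In case (ii), put $\lambda=C_2\ell$. Drop the pieces that meet $P$ in fewer than $e^{-\lambda}k$ points. This removes from $z$ a vector of squared norm at most $2e^{D-\lambda}/k$. Apply Corollary~\ref{cor:dil} to the restrictions of $z$ to the other pieces, with $w_i=|A_i|/k$, so that $\bar H\le2^{-j}D$. The targets are the sets $\Spec_w$ of their sum, for levels $w\ge b/100$, measured by $\mu$. The union $Q$ of the covers works with constant probability, because the discarded sets have mass $O(ne^{-\lambda}/k)$.

In both cases $\mu(Q)\le e^{O(\ell)}/(\kappa ku_0^2)$, and $Q$ costs $O(2^{-j}Dn/b^2)$. Theorem~\ref{thm:locate}, applied with $y_Q$, $P$ and $Q$, gives $P'$ within the same cost. By \eqref{eq:u0} this cost is $O(2^{-j+j/50}\kappa^{-1/2}Xn)$. As $\kappa\ge2^{-j/4}$, the claim follows. The constant in the bound on $|P'|$ does not depend on $C_1,C_2,C_*$.

\emph{Accounting.} By the maximality of $\rho$, we have $|S'\cap P'|\gsim\kappa k$. The move adds $P'$ to the known set for scale $D$ and sets $d(a)=D$ on $S'\cap P'$. Each point enters scale $D$ at most once, so that known set has size at most $e^{C_1D}k$. The timed cost is covered by charging $O(2^{-j(a)/10}n/k)$ to each moved point. When $a$ moves from $d$ to $D$,
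\[
2^{-j(a)}\lsim\frac dn+\frac1D+\min\Big(1,\frac{H(a)}D\Big)1_{H(a)<C_*d}.
\]
Along the moves of a fixed point, the $1/10$th powers of the first two terms are bounded by geometric series. The same holds for the third term when $D\ge H(a)$, and only $O(1)$ moves have $D<H(a)<C_*d$. Each point is thus charged $O(n/k)$ in total.
\end{proof}

\subsection{Approximation in the uniform measure}

Let $x$ be $k$-sparse with $\|x\|_2^2\le1/k$. Its \emph{layer} $0$ is its restriction to $\{|x|\le2/k\}$, and its layer $i\ge1$ is its restriction to $\{2^i/k<|x|\le2^{i+1}/k\}$. A nonzero layer $i$ is $2^{1-i}$ times a $(k/4^i)$-flat vector. When we work with $x$ at level $u$, we work with this flat vector at level $2^{\lfloor i/2\rfloor}u$; if that number exceeds $1$, nothing needs to be described. With this convention the thresholds of the layers add up to $O(u)$, and the graded or timed cost of layer $i$ is multiplied by $O(2^{-i})$.

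\begin{lem}\label{lem:approx}
Let $x$ be $s$-sparse with $s\|x\|_2^2\le1$, where $s$ and $\|x\|_2$ are known within a factor $2$, and let $D\ge C$. At graded cost $O(s\|x\|_2^2Dn)$, without pointers, we can describe functions $g_u$ with
\[
\mass(\{|\hat x-g_u|>Cu\})\lsim e^{-D/2}\|x\|_2^2.
\]
\end{lem}

\begin{proof}
By scaling, assume $s=k$ and $\|x\|_2^2\le1/k$. Treating layer $i$ with $D+4i$ in place of $D$ reduces the lemma to the following statement for powers of four $D\ge C$: for $k$-flat $x$, graded cost $C_3Dn$ suffices for $\mass(\{|\hat x-g_u|>4u\})\le C_3e^{-D/2}/k$.

For $D\ge D_{\max}$ this follows from Lemma~\ref{lem:descent} with $P=G$. We continue by downward induction. The sets $P_{D,u}$ of Lemma~\ref{lem:schedule} have graded cost $O(Dn)$. Order $\supp\,x$ by the moment at which a point enters $P_{D,u}$, with points that never enter last. Let $\kappa$ be the power of two nearest to $e^{-D/4}$, and cut the support into at most $1/\kappa$ consecutive \emph{blocks} of size at most $\lceil\kappa k\rceil$. At each level, some initial blocks lie inside $P_{D,u}$, at most one block is \emph{split}, and the rest lie outside. We name this division at each level.

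Lemma~\ref{lem:descent}, with blocks as labels, approximates the transform of the inside part within $u$ everywhere, at graded cost $O(Dn)$. We approximate the outside part by zero. It takes $O(1/\kappa)$ values as $u$ varies. For each value, apply \eqref{eq:tail} at the lowest level where it occurs, and then \eqref{eq:mass}. The sets on which its transform exceeds $2u$ thus have total mass $O(e^{-3D/4}/k)$.

A split block has at least two points, so $x$ restricted to it is $2\kappa$ times a $2\kappa k$-flat vector. Apply the induction hypothesis to that vector with scale $4D$ and level $u/(8\kappa)$. This gives error at most $u$. Summed over the blocks, the graded cost is $O(\kappa C_3Dn)$ and the exceptional mass is $O(C_3e^{-2D}/k)$. For $D\ge C$ and large $C_3$, the induction closes.
\end{proof}

\subsection{Approximation on the sample}

Assume now that $\delta\le1/2$ is a power of two and that $N\ge(k/\delta)^C$. Let $\mathcal X$ be an $N^{-2}$-net, of size $N^{O(k)}$, in the set of $k$-sparse vectors with $\|x\|_2^2=1/k$. Let $D_0<D_{\max}$ be the first scale above $C\log(1/\delta)$, and let $K$ be a large absolute constant. Given $x$, take $g_u$ from Lemma~\ref{lem:approx} with $D=D_0$. Let $U(t)$ be the largest level $u$ with $|\hat x(t)-g_u(t)|>10Ku$, or $0$ if there is none. Then $\int U^2d\mu\lsim e^{-D_0/2}/k$. The next lemma gives a similar bound on the sample.

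\begin{lem}\label{lem:outlier}
Draw $N^2$ independent tapes. With probability at least $1-N^{-6}$, Lemma~\ref{lem:union} holds for all of them, and every $x\in\mathcal X$ has a tape on which the functions $g_u$ have actual graded cost $O(D_0n)$ and
\[
\int U^2\,d\nu\lsim n/m+e^{-D_0/4}/k.
\]
\end{lem}

\begin{proof}
Fix $x$ and the sample. We build a record of timed cost $O(n)$. A graded record that belongs to a scale $D$ has its level $u$ sent at time $D/u^2$, which divides its cost by $D$. In particular we can afford the $g_u$, and $O(n)$ further bits for every pair $(D,u)$.

\emph{Decompositions.} Run Lemma~\ref{lem:schedule} on every layer of $x$, at total timed cost $O(n)$. Fix a scale $D$ with $D_0<D<D_{\max}$. Call the layers $i\le D$ light, and let $P_{D,u}$ be the union of their sets. Any restriction $z$ of the light layers to points outside $P_{D,u}$ satisfies
\begin{equation}\label{eq:tail2}
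\int(|\hat z|-Cu)_+^2\,d\mu\lsim D^2e^{-D}/k.
\end{equation}
Cut the support of the light layers into $O(e^{D/4})$ blocks, as in the proof of Lemma~\ref{lem:approx}. Let $x^{\rm in}_u$ be the restriction of $x$ to the blocks inside $P_{D,u}$. Decompose the support of each light layer $i$ into pieces, with $k/4^i$ in place of $k$. Call a piece $A$ active at level $u$ if
\[
H(A)\le C_4D\quad\text{and}\quad|A\cap\supp\,x^{\rm in}_u|\ge e^{-2C_4D}k,
\]
where $C_4$ is a large constant. Let $x^{\rm act}_u$ be the restriction of $x$ to the active pieces. Both $x_u^{\rm in}$ and $x^{\rm act}_u$ have growing supports and take $O(e^{D/4})$ values.

By \eqref{eq:pieces}, the support of $x^{\rm in}_u$ outside the active pieces has energy at most $e^{-cC_4D}k^3$. This part of $x$ is $2^{D+1}$ times a $k$-flat vector. Apply Corollary~\ref{cor:low} to each of its values, with $\lambda$ a large multiple of $D$. At graded cost $O(n)$ we get sets $Q^{\rm low}_u$ of measure at most $e^{CD}/(ku^2)$ that cover its sets $\Spec_u$ up to mass $O(e^{-D}/k)$.

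Next apply Lemma~\ref{lem:approx} at scale $D$ to the sum of the layers $i>D$, to each split block, and to each split block with the active pieces removed. (The active pieces do not change while a block is split.) These vectors have sparsity $O(e^{-D/4}k)$, and their squared norms add up to $O(1/k)$. So the graded cost is $O(n)$. Let $Q^{\rm mid}_u$ be the set on which one of the three current approximations has modulus at least $Cu$. Then $\mass(Q_u^{\rm mid})\lsim1/k$. Outside $Q_u^{\rm mid}$ and sets of mass $O(e^{-D/2}/k)$, the three transforms are $O(u)$.

For $\theta\ge1$, call $t$ \emph{$\theta$-exceptional at $(D,u)$} if $t\notin Q_u^{\rm mid}$ and at least one of the following holds:
\[
|\hat x(t)-\wh{x^{\rm in}_u}(t)|\ge\theta Ku;\qquad\qquad
t\notin Q_u^{\rm low}\ \text{ and }\ |\hat x(t)-\wh{x^{\rm act}_u}(t)|\ge\theta Ku.
\]
At $D=D_0$ the condition is instead $|\hat x(t)-g_u(t)|\ge\theta Ku$. No point is exceptional at $D_{\max}$. The blocks outside $P_{D,u}$ are controlled by \eqref{eq:tail2} and \eqref{eq:mass}, as before. Hence, for each $D$, the sets of $1$-exceptional points have mass $O(e^{-D/2}/k)$.

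\emph{Assigning sample points.} Consider a sample point $t$ with $U(t)=u>0$. If $|g_u(t)|\ge5Ku$, put $D=D_0$. Otherwise $|\hat x(t)|\ge5Ku$, and we let $D\ge D_0$ be the least scale such that $t$ is not $3$-exceptional at $(4D,u)$. Put $t$ into the target $V_{D,u}$. These targets are disjoint, and their members are $3$-exceptional at $(D,u)$. Everything below that concerns $V_{D,u}$ is sent at time $4D/u^2$, and points only to members of $V_{D,u}$.

\emph{Small sets that contain the targets.} We describe sets $R_{D,u}$ with $\mass(R_{D,u})\lsim e^D/k$ for each $D$. If $4D=D_{\max}$, take $R_{D,u}=G$. Otherwise use the decomposition at scale $4D$. A member of $V_{D,u}$ with $|g_u|<5Ku$ that is not in $Q_u^{\rm mid}$ satisfies $|\wh{x_u^{\rm in}}|\ge2Ku$. Moreover, it lies in $Q_u^{\rm low}$ or satisfies $|\wh{x_u^{\rm act}}|\ge u$. Cover the members of the latter kind by Corollary~\ref{cor:dil}, with $\lambda=C(D+\log n)$. Here a piece $A$ of layer $i$ has weight $w_A=2^{i+1}|A|/k$, and its known set is $P_{4D,u}$ at the level where it becomes active. The timed cost, summed over $D$, is at most a constant times
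\[
\sum_D\frac1D\Big(\log^2n+n\sum_{A:\,H(A)\le4C_4D}w_AH(A)\Big)\lsim n .
\]
Let $Q_u$ be the union of this cover and $Q_u^{\rm low}$. Run Lemma~\ref{lem:descent} for $x^{\rm in}_u$, with $P=P_{4D,u}$ and blocks as labels. Correct until the points of $Q_u$ with error at least $u$ have measure at most $e^{-\lambda}/(ku^2)$, both in $G$ and in $V_{D,u}$. The graded cost is $O(D\lambda)$, so the total timed cost is $O(\sum_D(D+\log n))=O(n)$.

Let $R_{D,u}$ consist of $Q_u^{\rm mid}$, the points of $Q_u$ whose estimate has modulus at least $2u$, and the set $\{|g_u|\ge5Ku\}$. The mass bound follows from \eqref{eq:mass}, since at scale $4D$ the vector $x_u^{\rm in}$ takes $O(e^D)$ values.

\emph{Test sets.} Run one more descent, for $x$ itself with $P=G$, shared by all pairs $(D,u)$. The label of a point lists, for every scale, the levels at which it enters $x^{\rm in}_u$ and $x^{\rm act}_u$. There are $n^{O(\log n)}$ labels, so the sum of $u^2$ over the corrections is $O(n)$. For each pair $(D,u)$, correct the estimates of the transforms that define exceptional points at $(D,u)$. Stop when the points of $R_{D,u}$ with an error of at least $u$ have measure $O(e^{-2D}\mu(R_{D,u}))$, both in $G$ and in $V_{D,u}$. A correction costs $O(D)$ at time $4D/u^2$, so the timed cost is $O(n)$.

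Let $F_{D,u}$ be the known set of points of $R_{D,u}$ that are $2$-exceptional according to the estimates. Then $\mass(F_{D,u})\lsim e^{-D/2}/k$. Each member of $V_{D,u}$, with probability at least $0.99$, lies in $F_{D,u}$, is used, or is among the discarded or inaccurately estimated members. For the last kind, the sum over $u$ of $u^2$ times their $\nu$-measure is $O(e^{-D}/k)$. Our cost bounds allowed at least $D$ for each pointer into $V_{D,u}$, so the sum of $U^2$ over used points has mean $O(n)$.

\emph{Conclusion.} By Markov's inequality, with probability at least $1/2$ over the tape, the costs are within a constant factor of their bounds and
\begin{equation}\label{eq:caught}
m\int U^2d\nu\lsim n+\frac{me^{-D_0}}k+\sum_{D,u}u^2\,\#\{\text{unused members of }V_{D,u}\text{ in }F_{D,u}\}.
\end{equation}
So, for every sample, all $x\in\mathcal X$ have such a tape except with probability $|\mathcal X|2^{-N^2}$. For each time $X$, apply Lemma~\ref{lem:union}(a) to the record up to time $X$, of cost $s_X$, with $\phi=\max\frac D41_{F_{D,u}}$. The maximum is over the pairs with $4D/u^2=X$. Dividing by $X$ and summing, we bound the last term of \eqref{eq:caught} by a constant times
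\[
\sum_X\frac{s_X+n}X+m\sum_{D\ge D_0}e^{D/4}\,\mass(F_{D,u})\lsim n+\frac{me^{-D_0/4}}k.\qedhere
\]
\end{proof}

\subsection{The main theorem}

\begin{thm}[Main]\label{thm:main}
Let $N\ge2$ and $1\le k\le N$ be any integers, and let $0<\delta,\gamma\le1/2$. If
\[
m\ge C\delta^{-2}k\big(\log^4(1/\delta)\log N+\log(1/\gamma)\big),
\]
then the random partial Fourier matrix has RIP of order $k$ with constant $\delta$ with probability at least $1-\gamma$.
\end{thm}

\begin{proof}
Let $\Delta_N$ be the least RIP constant of order $k$. First let $N\ge(k/\delta)^C$ be prime and $m\ge\delta^{-2}\log^3(1/\delta)\,kn$. We show that $\Delta_N\lsim\delta$ on the event of Lemma~\ref{lem:outlier}. It suffices to consider $x\in\mathcal X$.

Put $h_2=0$, and let $h_u(t)$ be the point nearest to $g_u(t)$ in the disc of radius $30Ku$ around $h_{2u}(t)$. Let $h$ be the function at the lowest level, and put $h_u=h$ below that level. Then $|h-h_u|\le30Ku$, and $h_u(t)=g_u(t)$ at all levels $u>U(t)$. So $|\hat x-h|\lsim U+1/N$. Thus $\hat x-h$ has norm $O(\delta/\sqrt k)$ in both $L^2(\mu)$ and $L^2(\nu)$. It remains to show that $|\int|h|^2d(\nu-\mu)|\lsim\delta/k$.

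Let $A_w$ be the set of $t$ for which $w$ is the largest level with $|h_w(t)|\ge60Kw$. On $A_w$ we have $|h|\ge30Kw$, and $|h_u|\lsim w$ for $u\le2w$. Hence $\sum_ww^2\mu(A_w)\lsim1/k$. Outside these sets $|h|\lsim1/N$. On $A_w$ we may replace $|h|^2$ by $|h_{\delta w}|^2$, at a relative error $O(\delta)$. Write $|h_{\delta w}|^21_{A_w}$ as $|h_w|^21_{A_w}$ plus the sum of the functions $(|h_u|^2-|h_{2u}|^2)1_{A_w}$ for $\delta w\le u<w$. The term of index $u\le w$ is $O(uw)$ in modulus. It is determined by a record without pointers of cost $s_u\ge n$, where $\sum_uu^2s_u\lsim D_0n$. Apply Lemma~\ref{lem:union}(b), and then Cauchy--Schwarz for each fixed ratio $u/w$. The total deviation is at most a constant times
\[
\sum_w\sum_{\delta w\le u\le w}uw\Big(\sqrt{\frac{\mu(A_w)s_u}m}+\frac{s_u}m\Big)
\lsim\log(1/\delta)\sqrt{\frac{D_0n}{km}}+\frac{D_0n}{\delta m}\lsim\frac\delta k .
\]
Since $\Delta_N\le k$ always, we conclude that $\E\Delta_N\lsim\delta$.

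For general $N$, apply this to a prime between $(N/\delta)^C$ and $2(N/\delta)^C$. Proposition~\ref{prop:prime} then gives $\E\Delta_N\lsim\delta$. For $k$-sparse unit vectors, the functions $|\hat x|^2$ are bounded by $k$ and have variance at most $k$. By Talagrand's inequality in Bousquet's form \cite{Bou02}, with probability at least $1-\gamma$,
\[
\Delta_N\lsim\E\Delta_N+\sqrt{k\log(1/\gamma)/m}+k\log(1/\gamma)/m\lsim\delta .
\]
Rescaling $\delta$ by a constant completes the proof.
\end{proof}

\section{Locating the support}\label{sec:locate}

We now prove Theorem~\ref{thm:locate}, using only Sections~\ref{sec:records} and~\ref{sec:cover} and the appendix. All targets in this section are measured by $\mu$.

\subsection{Large correlation}

\begin{lem}\label{lem:large}
Theorem~\ref{thm:locate} holds when $u\ge e^{-D}$.
\end{lem}

\begin{proof}
Put $k'=N/k$, so that $\|y\|_2^2\le e^D/k'$. Replace $x,y$ by vectors that attain $\beta(x,y)$. Delete from $y$ the points with $|\hat x|<u/8$. At most $64k'/u^2$ points remain. Then delete the entries of modulus above $8e^D/(uk')$ or below $u^3/(512k')$. Each of these three deletions loses at most $u/8$ in correlation.

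The rest of $y$ has $O(D)$ parts $y_w$. Decompose their supports, and that of $x$, into pieces. By \eqref{eq:holder} and \eqref{eq:pieces}, deleting the pieces with $H(A)>CD$ loses at most $u/8$ more. Now $\beta(x,y)\ge u/2$, and each of $x,y$ is a sum of $e^{O(D)}$ vectors satisfying \eqref{eq:mixture} with $H_i=O(D)$. Also $|P|\le e^{\ell_0}k$ and $|Q|\le e^{\ell_0}k'$, where $\ell_0=\min(n,\ell+2D)$.

We halve the exponent repeatedly. Put $\ell_j=2^{-j}\ell_0$, $\lambda_j=c\ell_j$ and $\eps_j=c2^{-j/4}+e^{-\lambda_j/2}$. Suppose that $\lambda_j\ge CD$, and that the current $x,y$ are supported on known sets $P,Q$ of sizes at most $e^{\ell_j}k$ and $e^{\ell_j}k'$. Drop the pieces of $x$ that meet $P$ in fewer than $e^{-\lambda_j}k$ points. Their total $\ell_1$ norm is at most $\eps_ju$. Replace $x$ by a vector that attains the correlation. Apply Lemma~\ref{lem:dil}, with parameters $\ell_j,\lambda_j,\eps_j$, to the single target $Q\cap\Spec_{\eps_ju}(x)$. The resulting set $Q'$ has size at most $e^{\ell_j/2}k'$, and $y$ has $\ell_1$ norm at most $\eps_ju$ on the discarded set. So, with probability at least $1/2$, restricting $y$ to $Q'$ loses only an $O(\eps_j)$ fraction of the correlation. Then do the same with the roles of $(x,P,k)$ and $(y,Q,k')$ exchanged.

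We stop when $\lambda_j<CD$. At that point $|P|\le e^{O(D)}k$. The correlation is still at least $u/4$, because $\sum_j\eps_j$ is small. The cost is $O(n+\sum_j\eps_j^{-3}u^{-2}D\ell_j)=O(n+u^{-2}D\ell)$.
\end{proof}

\begin{cor}\label{cor:peel}
Let $|S|\le k$ and $H\ge1$. At cost $e^{CH}n$ we can describe a set $P$ with $|P|\le e^{CH}k$ and $\En(S\setminus P)\le e^{-H}k^3$.
\end{cor}

\begin{proof}
If $H\ge n$, take $P=G$. Otherwise suppose the uncovered part $S'$ has energy above $e^{-H}k^3$. Put $x=1_{S'}/k$ and $y=(k/N)|\hat x|^3$. Then $\|y\|_1\le1$, $\|\hat y\|_2^2\le k$ and $\beta(x,y)\ge e^{-H}$. Lemma~\ref{lem:large}, with $u=e^{-H}$ and $D=2H$, covers at least $e^{-H}k/100$ points of $S'$. Repeat this at most $100e^H$ times.
\end{proof}

\subsection{Hashing}

In the next lemma, direct sampling would cost $u^{-2}\ell\tau$. The lemma replaces the product $\ell\tau$ by a sum.

\begin{lem}\label{lem:hash}
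Let $D,\ell,\tau\ge1$. Let $y$ be supported on a known set $Q$ with $\mu(Q)\le e^\ell/(ku^2)$, and suppose $\|y\|_1\le1$ and $\|\hat y\|_2^2\le ku^2$. Let $P$ be known with $|P|\le e^\tau k$, and put $S=P\cap\Spec_u(y)$. At cost
\[
O\big(u^{-2}D(D+\ell+\tau)+(e^D\tau\log(4/u))^Cn\big)
\]
we can describe a set $P'$ with $|P'|\le e^{CD}k$ and $\sum_{a\in S\setminus P'}|\hat y(a)|^2\le e^{-D}ku^2$.
\end{lem}

\begin{proof}
It suffices to achieve $|S\setminus P'|\le e^{-D}k$. Indeed, we can then apply that statement with $(2^iu,\,4^{-i}k,\,D+2\ln(i+1)+C,\,\tau+2i)$ in place of $(u,k,D,\tau)$, for each $i\ge0$ with $\Spec_{2^iu}(y)$ nonempty, and take the union. Note that $|S|\le k$. We may assume $D\ge C$.

For a large constant $A$, put $L_0=e^{4D}$ and $L_1=e^{AD}$. Put $L_{i+1}=L_i^2$ until we reach the first $r\ge1$ with $L_r\ge(e^D\tau)^A$, and put $L_{r+1}=e^\tau L_r$. Let $M_i=\max(1,\lfloor N/(kL_i)\rfloor)$. By Corollary~\ref{cor:peel}, describe sets $P_1,\dots,P_r$ with $|P_i|\le L_i^{1/2}k$ and $\En(S\setminus P_i)\le L_i^{-c}k^3$. Put $P_{r+1}=P$.

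\emph{Buckets.} Draw a uniform nonzero $v\in G$ from the tape. An interval of length $M$ is a set $b+\{0,\dots,M-1\}v$. Cover $G$ by $O(L_0k)$ intervals of length $M_0$, called buckets, so that each point lies in at most two. Each bucket keeps a candidate interval, initially the whole bucket. Stage $i$, for $0\le i\le r$, shrinks it from length $M_i$ to length $M_{i+1}$. When the length has become $M_i$ with $i\ge1$, a bucket whose interval meets $P_i$ outputs one common point and retires. If the length becomes $1$, each remaining bucket outputs its point and we stop. Let $P'$ be the set of outputs, so that $|P'|\lsim L_0k$.

Call $a\in S$ good if the following hold.
\begin{enumerate}
\item[(i)] No point $a+jv$ lies in $S$ with $0<|j|<M_0$, or in $P_i$ with $0<|j|<M_i$.
\item[(ii)] $\sum_{0<|j|<N/2}\min(1,M_i^2/j^2)\,|\hat y(a+jv)|^2\le cu^2$ for all $i\le r$ with $M_i>1$.
\end{enumerate}
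Since $jv$ is uniform on $G\setminus\{0\}$, the sum in (ii) has mean $O(u^2/L_i)$, and each $a\in S$ is good with probability $1-O(e^{-4D})$. For $1\le i\le r$ with $M_i>1$, put $S_i=(S\setminus P_i)+\{-2M_i,\dots,2M_i\}v$. Its indicator is dominated by a convolution. Separating the frequency $0$ in the formula for the energy gives
\[
\E_v\,\En(S_i)\lsim(kM_i)^4/N+M_i^3\,\En(S\setminus P_i).
\]
So, with probability $1-O(e^{-4D})$, we have $\En(S_i)\le L_i^{-c}(kM_i)^3$ for all these $i$. Fix such a $v$. By (i), a good point $a$ that never leaves the candidate interval of its bucket is eventually output. If that bucket takes part in stage $i\ge1$, then $a\notin P_i$.

\emph{A measurement.} Consider stage $i$. Put $M=M_i$, $k_1=kM$ and $w_0=k_1u^2/N$. Let $I=\{s\in G:|s|\le N/(1000M)\}$ and $W(j)=|I|^{-1}\sum_{s\in I}e(js)$. For a uniform $\xi\in G$, let $y^\xi(t)=y(t)1_I(vt-\xi)/\mu(I)$. Then
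\begin{equation}\label{eq:alias}
\wh{y^\xi}(b)=\sum_{j\in G}W(j)\,e(-j\xi)\,\hat y(b+jv).
\end{equation}
Here $W(j)\ge0.999$ for $|j|\le2M$, and $|W(j)|\lsim\min(1,M/|j|)$. By Markov's inequality, with probability at least $0.999$ we have $\|y^\xi\|_1\lsim1$ and $\|y^\xi\|_2^2\lsim w_0$, and the known set $\{t\in Q:vt-\xi\in I\}$ has size $O(e^\ell/w_0)$. Otherwise the measurement is abandoned.

In stage $0$ we send a $cu^2$-sample $Z$ of $y^\xi$, at cost $O(\ell/u^2)$. In later stages we first shrink the known support. Let $T$ be the known set of points $b-j_0v$, where $b$ is the left end of the interval of a remaining bucket and $0\le j_0<M$. Then $|T|\lsim L_0k_1$, and $T'=T\cap S_i$ has energy at most $L_i^{-c}k_1^3$. Put $\lambda_i=C(D+i)$ for $i<r$ and $\lambda_r=CD$. Let $\lambda$ run through successive halvings from $c\log L_i$ down to a value in $[\lambda_i,2\lambda_i)$; this is possible if $A$ is large. Starting with $y^\xi$, do the following for each $\lambda. Delete the entries of the current vector that are smaller than $e^{-\lambda}w_0$, apply Lemma~\ref{lem:low} with $(T,T',k_1)$ in place of $(P,S,k)$, and keep only the covered part.

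If the known support had size $e^{\ell'}/w_0$, such a step costs $O(e^{-2\lambda}\ell'/u^2+n)$ and leaves a known support of size $e^{O(\lambda)}/w_0$. Outside $e^{-\lambda}k_1$ points of $T'$, it changes the transform on $T'$ by a vector of squared norm $O(e^{-\lambda}k_1u^2)$. So the total change is at most $u/1000$ at all but $O(e^{-\lambda_i}k_1)$ points of $T'$. We now send a $cu^2$-sample $Z$ of the final vector. The whole measurement costs
\begin{equation}\label{eq:measure}
O\big(u^{-2}(\lambda_i+L_i^{-c}\ell)+n\log L_i\big).
\end{equation}

Finally, the decoder draws a uniform $j_0\in\{0,\dots,M-1\}$ and computes $e(j_0\xi)\hat Z(b-j_0v)$ for each bucket. Let $a=b+jv$ be a good point in the candidate interval. By (ii), the terms of \eqref{eq:alias} at $b-j_0v$ that do not involve $\hat y(a)$ have a sum whose mean square over $\xi$ is $O(cu^2)$. The sampling error is controlled by \eqref{eq:maurey}. Also $b-j_0v\in T'$ when $i\ge1$, and each point of $T$ belongs to at most two buckets. Hence, after we give up $O(e^{-\lambda_i}k)$ good points (none in stage $0$), each remaining one has the following property: with probability at least $0.99$, the computed value is $e(-j\xi)\hat y(a)$ within relative error $1/50$.

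\emph{Shrinking the interval.} Put $M'=M_{i+1}$. Draw a uniform integer $s\in[0,N/M')$ and measure at $\xi$ and at $\xi+s$. With probability at least $0.98$, the ratio of the two phases is within $0.1$ of $e(js)$. Make $C\log L_{i+1}$ independent such pairs. Consider the $O(L_{i+1})$ multiples $j'\in[0,M)$ of $\max(1,\lfloor M'/100\rfloor)$. Accept $j'$ if $e(j's)$ is within $0.2$ of the ratio for at least $90\%$ of the pairs. The $j'$ nearest to $j$ passes one pair with probability at least $0.98$. If $|j'-j|\ge M'/2$, then $(j'-j)s/N$ runs in small steps over an interval of length about $1/2$ or more, so $j'$ passes with probability at most $1/2$. Thus, except with probability $1/L_{i+1}$, some $j'$ is accepted and every accepted $j'$ satisfies $|j'-j|<M'/2$. This determines a subinterval of length $M'$ that contains $a$.

The expected number of lost points of $S$ is $O(e^{-4D}k)$, so the procedure succeeds with constant probability. Stage $0$ costs $O(D\ell/u^2)$. By \eqref{eq:measure}, and apart from terms that total $(e^D\tau)^Cn$, the stages $0<i<r$ cost $O(u^{-2}(\log^2L_r+\ell))$ and stage $r$ costs $O(u^{-2}(\tau+D)(D+L_r^{-c}\ell))$. Since $\log L_r\lsim D+\log\tau$ and $L_r^c\ge\tau+D$, the claimed bound follows.
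\end{proof}

\subsection{A cheap cover on one side}

To use Lemma~\ref{lem:hash} we need $\tau$ to be at most a small power of $1/u$. The next lemma arranges this for one of the two vectors.

\begin{lem}\label{lem:oneside}
Let $x$ be $k$-flat, $\|y\|_1\le1$ and $\|y\|_2^2\le k/N$. Let $u\le c$ and $\Lambda=\exp(\ln^8(1/u))$. At cost $O(n/u^2)$ we can describe sets $P_1,Q_1$ with $|P_1|\le\Lambda^2k$, $|Q_1|\le\Lambda^2N/k$ and $\beta(x_{G\setminus P_1},y_{G\setminus Q_1})\le u$.
\end{lem}

\begin{proof}
Call a quantity moderate if it is at most $\exp(O(\ln^7(1/u)))$. For a symmetric progression $T$ of dimension at most $\ln\Lambda$, put $T^*=\{q:|e(pq)-1|\le u^2\text{ for all }p\in T\}$. Translates of such sets $T$ and $T^*$ are called simple; naming one costs $O(n\ln\Lambda)$. A \emph{left probe} is a vector $z$ with $\|z\|_1\le1$ and $\|z\|_2^2\le\Lambda/k$, supported on a simple set of size at most $\Lambda k$. A \emph{right probe} is defined with $N/k$ in place of $k$. By Lemma~\ref{lem:sample} and \eqref{eq:maurey}, a set between $\Spec_\alpha(z)$ and $\Spec_{\alpha/2}(z)$ costs $O(\alpha^{-2}n\ln\Lambda)$ for any probe $z$.

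While there are a left probe $z$ and $\alpha\in[u,1]$ with $\|y_{\Spec_\alpha(z)}\|_1\ge u^{1.99}/\alpha^2$, add such a set to $Q_1$ and delete it from the support of $y$. Do the same for $x$, $P_1$ and right probes. The total cost is $O(u^{-1.99}n\ln\Lambda)$, and the size bounds follow from Parseval's identity. Afterwards, summing over dyadic thresholds shows that
\begin{equation}\label{eq:probe}
\sum_{t\in\Spec_\alpha(z)}|y(t)||\hat z(t)|\lsim u^{1.99}/\alpha\qquad(\alpha\ge u)
\end{equation}
for every left probe, and likewise for $x$ and right probes.

Suppose that still $\beta(x,y)>u$. Pass to maximizers, with $\hat xy\ge0$, and restrict $y$ to $\Spec_{u/2}(x)$. Then $\sum_t\hat x(t)y(t)\ge u/2$. By Proposition~\ref{prop:add}(b), we can remove disjoint sets $A$ from $\supp\,x$ until the remainder has energy at most $u^5k^3$. Each $A$ lies in a translate of a proper symmetric progression $T$ of dimension $O(\ln^6(1/u))$, and $k/|A|$ and $|T|/k$ are moderate. By \eqref{eq:holder}, the remainder has correlation at most $u^{5/4}$ with $y$. So for one of these sets, the left probe $z=(k/|A|)x_A$ satisfies $\sum_t|y||\hat z|\ge u/4$. Fix this $z$ and its progression $T$.

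By \eqref{eq:probe}, the points with $|\hat z|\ge u^{0.9}$ contribute only $O(u^{1.09})$. Hence $V=\Spec_{u/8}(z)$ satisfies $\|y_V\|_1\gsim u^{0.1}$. Replace $y$ by $y_V$. Then
\begin{equation}\label{eq:contra}
\sum_t\hat x(t)y(t)\gsim u^{1.1}.
\end{equation}
By Proposition~\ref{prop:add}(c), $(N/k)/|T^*|$ is moderate. Shifting by an element of $T^*$ changes $|\hat z|$ by at most $u^2$, so $V-T^*\subseteq\Spec_{u/16}(z)$. Thus $|V-T^*|/(N/k)$ is moderate too.

For $r,s\in G$, let $x^r$ and $y^s$ be the restrictions of $x$ and $y$ to $r+T$ and $s+T^*$, normalized in $\ell_1$. Let $p_r=\|x_{r+T}\|_1/|T|$ and $q_s=\|y_{s+T^*}\|_1/|T^*|$. Then $x=\sum_rp_rx^r$ and $y=\sum_sq_sy^s$, and each family of weights sums to at most $1$. For $a=r+p$ and $t=s+q$ we have $e(at)=e(as)e(rt)e(-rs)e(pq)$. Therefore the left side of \eqref{eq:contra} is at most
\begin{equation}\label{eq:rankone}
u^2+\sum_{r,s}p_rq_s\,|\wh{x^r}(s)|\,|\wh{y^s}(r)|.
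\end{equation}
Call $r$ light if $p_r|T|\le\Lambda^{-1/2}$, and call $s$ light if $q_s|T^*|\le\Lambda^{-1/2}$. The light $s$ have total weight at most $\Lambda^{-1/2}|V-T^*|/|T^*|\le u^2$. The function $r\mapsto\sum_sq_s|\wh{y^s}(r)|$ has $\ell_2$ norm at most $\sqrt k\,|V-T^*|/|T^*|$, while $\sum_{r\text{ light}}p_r^2\le\Lambda^{-1/2}/|T|$. So the light $r$ also contribute at most $u^2$.

For the other pairs, $x^r$ is a left probe and $y^s$ is a right probe. Both moduli in \eqref{eq:rankone} are at most $1$, and the terms in which both are below $u^{0.6}$ contribute at most $u^{1.2}$. For fixed $r$, the function $|\wh{x^r}|$ differs from $|\wh{x^r}(s)|$ by at most $u^2$ on $s+T^*$. So \eqref{eq:probe} bounds the sum of $q_s|\wh{x^r}(s)|$ over the $s$ with $|\wh{x^r}(s)|\ge u^{0.6}$ by $O(u^{1.39})$. The terms with $|\wh{y^s}(r)|\ge u^{0.6}$ are treated symmetrically. Thus \eqref{eq:rankone} is $O(u^{1.2})$, which contradicts \eqref{eq:contra}.
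\end{proof}

\subsection{Proof of Theorem~\ref{thm:locate}}

Let $A$ be a large constant. If $u\ge e^{-AD}$, apply Lemma~\ref{lem:large} with $AD$ and $A\ell$ in place of $D$ and $\ell$. Otherwise apply Lemma~\ref{lem:oneside} with $u/3$. By subadditivity, $\beta(x_{P_1},y)\ge u/3$ or $\beta(x,y_{Q_1})\ge u/3$. Put $\tau=\min(\ell,2\ln\Lambda)$. For large $A$, each application of Lemma~\ref{lem:hash} below costs $O(u^{-2}(D\ell+n))$.

In the first case, apply Lemma~\ref{lem:hash} to $y$ and the known set $P\cap P_1$, with $(u/6,\,36e^Dk,\,CD,\,2\ell)$ in place of $(u,k,D,\ell)$. The points with $|\hat y|<u/6$ contribute at most $u/6$ to $\sum_{a\in P_1}|x||\hat y|$. Here we first replace $y$ by a vector attaining the correlation, so that this sum is at least $u/3$. By Cauchy--Schwarz, the other points outside $P'$ contribute at most $u/100$. So $P'$ is as required.

In the second case, choose $x'$ with $|x'|\le|x|$ and $\sum_{t\in Q_1}|y||\wh{x'}|\ge u/3$. Apply Lemma~\ref{lem:hash} with the two sides exchanged: the vector is $x'$, its known support is $P$, the set to be searched is $Q\cap Q_1$, and $(u/6,\,36N/(ku^2),\,CD)$ replaces $(u,k,D)$. As before, we get a set $Q'$ with $|Q'|\le e^{CD}N/(ku^2)$ and $\sum_{t\in Q'}|y||\wh{x'}|\ge u/7$. Change the phases of $y_{Q'}$ to obtain $y'$ with $\sum_a|x||\wh{y'}|\ge u/7$.

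Since $|Q'|\|y'\|_2^2\le e^{CD}$, a $(cu^2/\ell)$-sample $Z$ of $y'$ costs $O(D\ell/u^2)$. Let $P'=\{a\in P:|\hat Z(a)|\ge u/28\}$. By \eqref{eq:maurey} and Parseval's identity, $\E|P'|\lsim e^Dk$, and $P'$ contains each point of $P\cap\Spec_{u/14}(y')$ with probability at least $0.99$. So with constant probability $|P'|\lsim e^Dk$ and $\beta(x_{P'},y)\ge u/28$. \qed

\appendix
\section{Useful tools}

A symmetric progression of dimension $d$ is a set $T=\{\sum_{i\le d}l_ig_i:|l_i|\le L_i\}$, with integers $L_i\ge1$. It is proper if these sums are distinct.

\begin{prop}\label{prop:add}
Let $S\subseteq G$ satisfy $|S|\le k$ and $\En(S)\ge k^3/K$, where $K\ge2$.
\begin{enumerate}
\item[(a)] There is $A\subseteq S$ with $|A|\ge K^{-C}k$ and $|A-2\cdot A|\le K^C|A|$.
\item[(b)] There is a proper symmetric progression of dimension $O(\log^6K)$ and size at most $K^Ck$, a translate of which contains at least $\exp(-O(\log^7K))k$ points of $S$.
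\item[(c)] If $T$ is a proper symmetric progression of dimension $d$ and $0<\eps\le1$, then at least $(\eps/8d)^dN/|T|$ points $q\in G$ satisfy $|e(pq)-1|\le\eps$ for all $p\in T$.
\end{enumerate}
\end{prop}

\begin{proof}
The Balog--Szemer\'edi--Gowers theorem gives $A\subseteq S$ with $|A|\ge K^{-C}k$ and $|A+A|\le K^C|A|$. By the Pl\"unnecke--Ruzsa inequalities, the iterated sumsets $A-A-A$ and $3A-2A$ have size at most $K^C|A|$; see \cite{TV06} for both results. This proves (a).

By Sanders's theorem \cite[Theorem 1.1]{San12}, $2A-2A$ contains a proper symmetric coset progression $T$ of dimension $O(\log^6K)$ and size at least $\exp(-O(\log^7K))|A|$. As $N$ is prime, $T$ is a proper symmetric progression ($G$ itself is one of dimension $1$). Some translate of $T$ contains at least $|A||T|/|A-T|\ge K^{-C}|T|$ points of $A$, which proves (b).

For (c), cut the $i$th coordinate of $(\mathbb R/\Z)^d$ into $\lceil7dL_i/\eps\rceil$ equal arcs. Choose the box that contains $(g_it/N)_{i\le d}$ for the most values of $t$, and subtract one such $t$ from all of them.
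\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
The sample has $O(\|z\|_1/w)$ points on average. Given their number, they are independent with law $\pi$ proportional to $\sum_\sigma z_\sigma$, and each phase costs two bits. Group the points of $Q$ by $j=\max(0,\lceil\log_2(|Q|\pi(t))\rceil)$, and let $\pi_j$ be the probability of group $j$. To send a point, first draw and send $j$. Then scan public uniform points of $Q$, accepting a point $t$ of group $j$ with probability $2^{-j}|Q|\pi(t)$, and send the position of the first accepted point. This costs $O(1+j+\log(1/\pi_j))$. The entropy of $j$ is $O(1+\E j)$. By Jensen's inequality, $\E j\lsim1+\log(1+|Q|\|\pi\|_2^2)\lsim\ell+\log(L/\|z\|_1)$. Finally, $\|z\|_1\log(L/\|z\|_1)\lsim L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
Prepare $\lfloor e^\lambda k\rfloor$ slots, and assign points to slots as they enter $P$. Let $\Omega$ consist of all triples (slot, label, fourth root of unity) and one extra element $*$. Let $p$ give mass $z_\sigma(a)/2$ to (slot of $a$, label of $a$, $\sigma$) for each $a$ that ever enters $P$, and the remaining mass to $*$. The decoder keeps a distribution $\pi$ on $\Omega$, which starts with mass $1/2$ on $*$ and is uniform elsewhere. Since $|\Omega|\|z\|_2^2\le e^{O(\lambda)}$, Jensen's inequality gives $\KL(p\|\pi)\lsim\lambda$.

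Given $z'$ and $t$, let $\chi$ equal $\sigma e(at)$ on the triples whose slot is currently assigned to a point $a$ and whose label is among those defining $z'$. Let $\chi=0$ elsewhere. Then $\wh{z'}(t)=2\E_p\chi$, and the estimate is $2\E_\pi\chi$. If it errs by at least $u$, the two bits name a fourth root of unity $\zeta$ such that $\phi=\mathrm{Re}(\zeta\chi)$ satisfies $\E_p\phi-\E_\pi\phi\ge u/4$. The decoder multiplies $\pi$ by $e^{u\phi/4}$ and normalizes. By Hoeffding's lemma, $\KL(p\|\pi)$ decreases by at least $u^2/32$.
\end{proof}

The last tool reduces a general modulus to a prime one. Recall that $\Delta_N$ is the least RIP constant of order $k$ for $m$ random rows modulo $N$.

\begin{prop}\label{prop:prime}
For any integers $N\ge2$ and $p\ge3N$, we have $\E\Delta_N\lsim\E\Delta_p+m^{-1/2}$.
\end{prop}

\begin{proof}
Let $F$ range over the functions $\theta\mapsto|\sum_{0\le a<N}x(a)\exp(2\pi\mathbf ia\theta)|^2$ on $\mathbb R/\Z$, where $x$ is a $k$-sparse unit vector. These are trigonometric polynomials of degree less than $N$ with mean $1$. By rounding uniform points of the circle, couple the samples $t_i\in\Z_N$ with independent uniform $s_i\in\Z_p$ so that $|t_i/N-s_i/p|\le1/N$.

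The de la Vall\'ee Poussin kernel $V$ reproduces polynomials of degree at most $N$, has degree less than $2N$, and satisfies $|V(\theta)|\lsim N(1+N|\theta|)^{-2}$ for $|\theta|\le1/2$. Since $p\ge3N$, the reproducing formula is exact on the grid of spacing $1/p$. Thus
\[
F(t_i/N)=\sum_{h\in\Z_p}c_{i,h}\,F((s_i+h)/p),\qquad|c_{i,h}|\lsim(N/p)(1+N|h|/p)^{-2},
\]
with real coefficients that do not depend on $F$. These bounds sum over $h$ to $O(1)$. Let $\eps_i$ be independent random signs. The contraction principle \cite[Theorem 4.4]{LT91}, applied for each $h$, gives
\[
\E\sup_F\Big|\sum_i\eps_iF(t_i/N)\Big|\lsim\E\sup_F\Big|\sum_i\eps_iF(s_i/p)\Big|.
\]
By symmetrization \cite[Lemma 6.3]{LT91}, the left side is at least $m\E\Delta_N/2$, and the expectation on the right is at most $2m\E\Delta_p+\sqrt m$.
\end{proof}

\end{document}
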